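\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\gothg}{{\mathfrak g}}
\newcommand{\goths}{{\mathfrak s}}
\newcommand{\su}{{\mathfrak{su}}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{A Schwarz lemma for Yang-Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in Uhlenbeck's $\epsilon$-regularity estimate on the four-ball, at every energy for which such an estimate can hold. The standard instanton is extremal, and the case of equality is determined. The estimate comes with a sharp monotonicity formula, and both apply to the self-dual curvature with no assumption on the anti-self-dual part. We deduce sharp decay and boundary gap theorems, and an asymptotically sharp estimate on any compact four-manifold.
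\end{abstract}

\maketitle

\thispagestyle{empty}

\section*{Introduction.}

Let $A$ be a connection over a ball $B_R \subset \R^4,$ whose curvature satisfies the \emph{Yang-Mills equation}
$$D_A^* F_A = 0.$$
The \emph{$\epsilon$-regularity theorem} of Uhlenbeck \cite{uhlenbeck} states that if $\|F_A\|_{L^2(B_R)}$ is sufficiently small, then
$$|F_A(0)| \leq C R^{-2} \|F_A\|_{L^2(B_R)}.$$
This estimate underlies the compactness theory of the equation. It fails at $\|F_A\|^2_{L^2} = 8\pi^2,$ because the standard instanton \cite{bpst} can be concentrated at a point. The problem considered here is to find the best possible estimate at each energy below this value.

The threshold itself is understood. Following the pointwise gap theorem of Bourguignon and Lawson \cite{bl}, Gursky, Kelleher, and Streets \cite{gks} proved that a Yang-Mills connection on $S^4$ with $\|F^+\|^2_{L^2} < 8 \pi^2$ is anti-self-dual. Vieira \cite{vieira} extended this to complete manifolds, and Tsukamoto \cite{tsukamoto} found a sharp pointwise gap for instantons on the cylinder. In the local theory, Waldron \cite{waldron} showed that $F^+$ obeys an $\epsilon$-regularity estimate of its own, even along the Yang-Mills flow (see also \cite{waldronyin}). Dayaprema and Waldron \cite{dw} reached the optimal threshold in this split estimate by a blowup argument. None of these methods identifies the best constant in the local estimate.

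For holomorphic maps from the unit disk to the sphere, the corresponding problem was solved by Dufresnoy \cite{dufresnoy}: if the image, counted with multiplicity, has a fraction $a < 1$ of the total area, then the spherical derivative at the origin is at most $\sqrt{a/(1-a)}.$ We prove the analogue for connections. Define $\psi \geq 0$ by
$$\frac{1}{8\pi^2} \int_{B_R} |F_A|^2 \, dV = \frac{\psi^2 (3 + \psi)}{(1 + \psi)^3}.$$
Then
$$|F_A(x)| \leq 4 \sqrt{3} \, \psi \, \frac{R^2}{(R^2 - |x|^2)^2},$$
and the same holds with $F_A^+$ in place of $F_A$ in both formulae (Theorem \ref{schwarz}, p. \pageref{schwarz}). We also show that the standard instanton has the most concentrated energy distribution (Theorem \ref{concentration}, p. \pageref{concentration}), obtain a sharp monotonicity formula (Theorem \ref{monotonicity}, p. \pageref{monotonicity}), and determine the case of equality in the pointwise estimate (Theorem \ref{rigidity}, p. \pageref{rigidity}). Section \ref{consequences} contains applications, including a version for general metrics (Theorem \ref{curved}, p. \pageref{curved}). That version is sharp only in the limit of small radius. We make no claim about the flow, or about higher dimensions.

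The proof starts from the scalar differential inequality for $|F^+|^{1/2}$ which underlies \cite{gks}. We regard the ball as hyperbolic space and rearrange this inequality by the method of Talenti \cite{talenti}. The use of hyperbolic isoperimetry on superlevel sets is due, for linear problems, to Kulikov \cite{kulikov}, following Nicola and Tilli \cite{nt}; see Kalaj \cite{kalaj} for higher dimensions. Other relatives are Chiti's inequality for eigenfunctions \cite{chiti} and the estimates of Bandle \cite{bandle} and Suzuki \cite{suzuki} for the Liouville equation. The main step is Proposition \ref{ode}, a comparison argument for the rearranged nonlinear inequality which remains valid up to the threshold.

\subsection*{Note on constants} All constants are explicit, except in Theorem \ref{curved}. There $C_M$ and $R_0$ depend only on the Riemannian manifold, and not on the bundle or the structure group. The first may increase, and the second decrease, from line to line.

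\section{Preliminaries}\label{prelims}

\subsection{Conventions}\label{conventions}
Let $P$ be a principal bundle with compact structure group $G$ over an oriented Riemannian four-manifold, and let $\gothg_P$ be its adjoint bundle. We fix an invariant inner product on $\gothg$ such that
\begin{equation}\label{bracket}
|[\xi, \eta]| \leq \sqrt{2} \, |\xi| \, |\eta|.
\end{equation}
Conjugating $\xi$ into a maximal torus shows that (\ref{bracket}) holds exactly when all roots have length at most $\sqrt{2}.$ The main examples are $\mathfrak{u}(n),$ $n \geq 2,$ with $|\xi|^2 = - \operatorname{Tr} \xi^2,$ and any simple $\gothg$ with long roots of length $\sqrt{2}.$ Each of these contains an isometric copy of the Lie algebra $\su(2)$ with its trace norm. Statements about sharpness refer to these examples.

Connections are smooth. We write $F = F_A,$ $D = D_A,$ and
$$|F|^2 = \sum_{i<j} |F_{ij}|^2, \qquad F^\pm = \tfrac12 (F \pm * F).$$
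The normalized energies of a measurable set $\Omega$ are
$$E^\pm(\Omega) = \frac{1}{8\pi^2} \int_\Omega |F^\pm|^2 \, dV, \qquad E(\Omega) = E^+(\Omega) + E^-(\Omega).$$
These are conformally invariant, as is the Yang-Mills equation. By the Bianchi identity, a Yang-Mills connection satisfies
\begin{equation}\label{closed}
D F^+ = 0, \qquad D^* F^+ = 0.
\end{equation}
Every statement about $F^+$ gives one about $F^-$ upon reversing orientation. On functions, $\Delta = \operatorname{div} \nabla.$

\subsection{The standard instanton}
Let $A_\lambda$ be the self-dual $SU(2)$-instanton of \cite{bpst}, with scale $\lambda > 0$ and center $0 \in \R^4.$ Its curvature satisfies
\begin{equation}\label{bpstnorm}
|F_\lambda|(x) = \frac{4 \sqrt{3} \, \lambda^2}{(\lambda^2 + |x|^2)^2}.
\end{equation}
Integrating, we find that $A_\lambda$ has $E(B_r) = N(r^2/\lambda^2),$ where
\begin{equation}\label{ndef}
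N(\psi) = \frac{\psi^2(3 + \psi)}{(1 + \psi)^3}, \qquad N'(\psi) = \frac{6 \psi}{(1 + \psi)^4}, \qquad N(1/\psi) = 1 - N(\psi).
\end{equation}
The function $N$ maps $[0, \infty)$ bijectively onto $[0,1).$ We denote its inverse by $\Psi,$ and put $\Psi(t) = \infty$ for $t \geq 1.$ Note that
\begin{equation}\label{asymptotics}
\Psi(t) \sim \sqrt{t/3} \quad (t \searrow 0), \qquad \Psi(t) \sim \sqrt{3/(1-t)} \quad (t \nearrow 1).
\end{equation}

\subsection{The Weitzenb\"ock formula and the Kato inequality}
In an oriented orthonormal coframe, put
$$\omega^1 = e^{12} + e^{34}, \qquad \omega^2 = e^{13} + e^{42}, \qquad \omega^3 = e^{14} + e^{23}.$$
Contraction with these forms defines three anticommuting orthogonal complex structures $J_1, J_2, J_3.$ Write
$$F^+ = \sum_a \phi_a \, \omega^a, \qquad |F^+|^2 = 2 |\phi|^2 = 2 \sum_a |\phi_a|^2,$$
and let $\nabla \phi_a$ denote the corresponding components of $\nabla F^+.$

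The next lemma is known. It combines the splitting of the Weitzenb\"ock formula (\cite{bl}; \cite{waldron}, \S 1.5) with the refined Kato inequality (\cite{rade}, \cite{gks}). We include the proof because we need the exact constant and the case of equality.

\begin{lemma}\label{subsolution}
Let $A$ be Yang-Mills, and define $u \geq 0$ by $|F^+| = \sqrt{3} \, u^2.$ Wherever $u > 0,$ there holds
\begin{equation}\label{uineq}
- \Delta u \leq 2 u^3 + K u,
\end{equation}
where $K$ is a universal multiple of $|Rm|.$

If the metric is flat and equality holds at a point, then at that point:
\begin{enumerate}
\item[(a)] the $\phi_a$ are orthogonal, of common length $\ell,$ and $[\phi_a, \phi_b] = - \sqrt{2} \, \ell \, \phi_c$ for each cyclic permutation $(a,b,c)$ of $(1,2,3);$
\item[(b)] each $\nabla_i \phi_a$ lies in the span of $\phi_1, \phi_2, \phi_3.$
\end{enumerate}
\end{lemma}

\begin{proof}
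Differentiating the Bianchi identity and using $D^*F = 0$ gives
$$\nabla^k \nabla_k F_{ij} = - 2 \sum_k [F_{ik}, F_{kj}] + (Rm \# F)_{ij},$$
where the last term is linear in $F$ and preserves the splitting of two-forms. As $4 \times 4$ matrices, self-dual and anti-self-dual forms make up two commuting subalgebras of $\mathfrak{so}(4).$ The self-dual part of the quadratic term therefore involves only $F^+,$ and its $\omega^1$-component is $4 [\phi_2, \phi_3].$ Hence
\begin{equation}\label{bochner}
\tfrac12 \Delta |\phi|^2 \geq |\nabla \phi|^2 + 12 \LA \phi_1, [\phi_2, \phi_3] \RA - 2K |\phi|^2,
\end{equation}
with equality in the flat case. By (\ref{bracket}),
\begin{equation}\label{cubic}
- \LA \phi_1, [\phi_2, \phi_3] \RA \leq \sqrt{2} \, |\phi_1| |\phi_2| |\phi_3| \leq \sqrt{2} \left( \tfrac13 |\phi|^2 \right)^{3/2}.
\end{equation}

Next, let $X_a = J_a \nabla \phi_a.$ The second equation of (\ref{closed}) reads $\sum X_a = 0.$ For a unit vector $\nu,$ the tensors $Y_a = J_a \nu \otimes \phi_a$ are mutually orthogonal. If $\bar{Y}$ is their mean, it follows that $\sum |Y_a - \bar{Y}|^2 = \frac23 |\phi|^2.$ Thus
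\begin{equation}\label{kato}
|\phi| \, \partial_\nu |\phi| = \sum_a \LA X_a, Y_a \RA = \sum_a \LA X_a, Y_a - \bar{Y} \RA \leq \sqrt{2/3} \, |\phi| \, |\nabla \phi|,
\end{equation}
so that $|\nabla \phi|^2 \geq \frac32 |\nabla |\phi||^2.$

In terms of $f = |F^+| = \sqrt{2} \, |\phi|,$ these inequalities combine to give
$$f \Delta f - \tfrac12 |\nabla f|^2 \geq - \tfrac{4}{\sqrt{3}} f^3 - 2 K f^2.$$
The left-hand side equals $2 f^{3/2} \Delta f^{1/2},$ and (\ref{uineq}) follows.

In the flat case, equality in (\ref{uineq}) requires equality in (\ref{cubic}). Since the left-hand side of (\ref{cubic}) is cyclically symmetric, this gives (a). It also requires equality in (\ref{kato}) for some $\nu.$ Then $(X_a)$ is a multiple of $(Y_a - \bar{Y}),$ which gives (b).
\end{proof}

For $A_\lambda$ we have $u = 2\lambda/(\lambda^2 + |x|^2),$ and $-\Delta u = 2u^3$ everywhere.

\subsection{Hyperbolic space}
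Let $B = B_1 \subset \R^4,$ with Euclidean metric $g_0,$ and put
$$\sigma = \frac{2}{1 - |x|^2}, \qquad \HH^4 = (B, \sigma^2 g_0).$$
For any metric $g$ on $B,$ if $h = \sigma^2 g$ and $v = u/\sigma,$ then
\begin{equation}\label{conformal}
\Delta_h v = \sigma^{-4} \left( \sigma \Delta_g u - u \Delta_g \sigma \right).
\end{equation}
Since $\Delta_{g_0} \sigma = 2 \sigma^3,$ Lemma \ref{subsolution} takes the following form on $\HH^4$:
\begin{equation}\label{vineq}
|F^+|_h = \sqrt{3} \, v^2, \qquad - \Delta_h v \leq 2v + 2v^3 \quad \text{where } v > 0.
\end{equation}

Radial functions will be written in terms of the Euclidean radius $r \in [0,1),$ and a dot will denote $r \, \frac{d}{dr}.$ The hyperbolic sine and cosine of the distance from the origin are
$$s = \frac{2r}{1 - r^2}, \qquad c = \frac{1 + r^2}{1 - r^2}.$$
If $V(r)$ is the hyperbolic volume of $B_r,$ then
\begin{equation}\label{sc}
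c^2 - s^2 = 1, \qquad \dot{s} = sc, \qquad \dot{c} = s^2, \qquad \dot{V} = 2\pi^2 s^4.
\end{equation}
Define $I$ by $I(V(r)) = 2\pi^2 s^3,$ the area of $\partial B_r.$ This function is increasing and concave, since $dI/dV = 3c/s.$ The \emph{isoperimetric inequality} \cite{schmidt} states that
\begin{equation}\label{isoperimetric}
|\partial \Omega| \geq I(|\Omega|)
\end{equation}
for every relatively compact open set $\Omega \subset \HH^4$ with smooth boundary.

\section{Rearrangement}\label{rearrangement}

This section concerns only scalar functions. We first reduce (\ref{vineq}) to an inequality in one variable, and then integrate that inequality.

\subsection{Reduction to one variable}
For a function $w \geq 0$ on $[0,1),$ put
\begin{equation}\label{me}
m_w(r) = \int_0^r (2w + 2w^3) \, s^4 \, \frac{d\rho}{\rho}, \qquad e_w(r) = \frac34 \int_0^r w^4 s^4 \, \frac{d\rho}{\rho} = \frac{3}{8\pi^2} \int_{B_r} w^4 \, dV_{\HH^4}.
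\end{equation}
The following is Talenti's argument \cite{talenti}. Until Theorem \ref{curved}, it will be used only on $\HH^4,$ with $\alpha = \beta = 1.$

\begin{lemma}\label{talenti}
Let $h$ be a metric on $B$ such that $\beta \, |\partial \Omega|_h^2 \geq I(|\Omega|_h)^2$ for all relatively compact open sets $\Omega$ with smooth boundary. Let $v \geq 0$ be continuous on $\bar{B},$ zero on $\partial B,$ and not identically zero. Assume that on $\{v > 0\}$ it is smooth and satisfies
$$- \Delta_h v \leq \alpha (2v + 2v^3).$$
Then there is a continuous nonincreasing function $w \geq 0$ on $[0,1),$ locally Lipschitz on $(0,1),$ such that $w(0) = \max v$ and
\begin{equation}\label{radialab}
- s^2 \dot{w} \leq \alpha \beta \, m_w \quad \text{a.e.}
\end{equation}
Moreover, for every measurable $\Omega$ with $|\Omega|_h \leq V(r),$
\begin{equation}\label{hl}
\frac{3}{8\pi^2} \int_\Omega v^4 \, dV_h \leq e_w(r) \leq \frac{3}{8\pi^2} \int_B v^4 \, dV_h.
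\end{equation}
\end{lemma}

\begin{proof}
Let $\mu(t) = |\{ v > t \}|_h,$ which is finite for $t > 0.$ Define
$$v^\#(a) = \inf \{ t \geq 0 \mid \mu(t) \leq a \}, \qquad w(r) = v^\#(V(r)).$$
The function $v^\#$ is nonincreasing, right-continuous, and equimeasurable with $v.$ This gives $w(0) = \max v$ and (\ref{hl}). Put
$$M(a) = \int_0^a \left( 2 v^\# + 2 (v^\#)^3 \right) da', \qquad \text{so that} \quad M(V(r)) = 2\pi^2 m_w(r).$$

By Sard's theorem, almost every $t \in (0, \max v)$ is a regular value. For such $t,$ the divergence theorem gives
$$\int_{\{v = t\}} |\nabla v| = - \int_{\{v > t\}} \Delta_h v \leq \alpha M(\mu(t)).$$
By the coarea formula, $-\mu'(t) \geq \int_{\{v = t\}} |\nabla v|^{-1}$ for almost every $t.$ The Cauchy-Schwarz inequality now yields
$$I(\mu(t))^2 \leq \beta \, |\{ v = t \}|_h^2 \leq - \alpha \beta \, M(\mu(t)) \, \mu'(t).$$
Let $L$ be a primitive of $\alpha \beta M / I^2$ on $(0, \infty).$ We have shown that the nonincreasing function $L \circ \mu$ has derivative at most $-1$ almost everywhere on $(0, \max v).$ If $0 < a < b$ and $v^\#(b) < t < v^\#(a),$ then $a < \mu(t) \leq b.$ Integrating over such $t,$ we obtain
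$$0 \leq v^\#(a) - v^\#(b) \leq L(b) - L(a).$$
Hence $v^\#$ is locally Lipschitz on $(0, \infty),$ and by (\ref{sc})
$$- \dot{w} \leq \alpha \beta \, \frac{2\pi^2 m_w}{(2\pi^2 s^3)^2} \cdot 2\pi^2 s^4 = \alpha \beta \, \frac{m_w}{s^2}$$
almost everywhere.
\end{proof}

\subsection{Comparison with the instanton}
For the standard instanton, the logarithmic derivative of $sv$ is a function of the enclosed energy. We show that in general this identity survives as an inequality, which can then be integrated twice.

\begin{prop}\label{ode}
Let $w \geq 0$ be continuous on $[0,1)$ and locally Lipschitz on $(0,1),$ with $w(0) > 0$ and
\begin{equation}\label{radial}
- s^2 \dot{w} \leq m_w \quad \text{a.e.}
\end{equation}
Then $\Psi(e_w(r)) / r^2$ is nondecreasing on $(0,1),$ and tends to $w(0)^2$ as $r \to 0.$
\end{prop}

\begin{proof}
Write $e = e_w.$ Since $s \sim 2r,$ we have $e \sim 3 w(0)^4 r^4$ as $r \to 0,$ and the value of the limit follows from (\ref{asymptotics}).

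Let $(0, r_1)$ be the maximal initial interval on which $w > 0$ and $e < 1.$ The functions below are locally Lipschitz on this interval, and the differential inequalities hold almost everywhere. Put
$$y = s w, \qquad q = \frac{m_w}{s^2 w} \geq 0, \qquad T = q - c.$$
Then $\dot{e} = \frac34 y^4,$ and (\ref{radial}) reads $\dot{w}/w \geq -q.$ By (\ref{sc}),
\begin{equation}\label{ydot}
\dot{y} \geq - T y.
\end{equation}
We also have
$$\dot{q} = 2s^2 + 2y^2 - 2cq - q \, \frac{\dot{w}}{w} \leq 2s^2 + 2y^2 - 2cq + q^2.$$
Subtracting $\dot{c} = s^2$ and using $c^2 - s^2 = 1,$ we obtain a Riccati inequality in which $r$ no longer appears:
\begin{equation}\label{riccati}
\dot{T} \leq 2 y^2 - (1 - T^2).
\end{equation}

Define the nondecreasing $C^1$ function
$$\Gamma(t) = \frac34 \int_{-\infty}^t (1 - \tau^2)_+ \, d\tau,$$
which maps $[-1,1]$ bijectively onto $[0,1].$ Let $\theta(r) \in (-1,1)$ be determined by $\Gamma(\theta) = e,$ so that
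\begin{equation}\label{thetadot}
(1 - \theta^2) \, \dot{\theta} = y^4.
\end{equation}
Since $\Gamma(\theta) = \frac14 (1 + \theta)^2 (2 - \theta),$ comparison with (\ref{ndef}) shows that
\begin{equation}\label{psitheta}
\Psi(e) = \frac{1 + \theta}{1 - \theta}.
\end{equation}
As $r \to 0$ we have $y \to 0$ and $q = O(r^2),$ so both $T$ and $\theta$ tend to $-1.$

We claim that $T \leq \theta.$ Indeed, (\ref{riccati}) and the inequality $z(2y^2 - z) \leq y^4$ give
$$r \frac{d}{dr} \Gamma(T) \leq \frac34 (1 - T^2)_+ \left( 2y^2 - (1 - T^2) \right) \leq \frac34 y^4 = \dot{e}.$$
Integrating from $0,$ we find $\Gamma(T) \leq \Gamma(\theta).$ As $|\theta| < 1,$ the claim follows.

Combining the claim with (\ref{ydot}) and (\ref{thetadot}), we have
$$r \frac{d}{dr} y^4 \geq - 4 \theta y^4 = - 4 \theta (1 - \theta^2) \, \dot{\theta} = r \frac{d}{dr} (1 - \theta^2)^2.$$
A second integration from $0$ yields
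\begin{equation}\label{ylower}
y^4 \geq (1 - \theta^2)^2.
\end{equation}
By (\ref{thetadot}), this means $\dot{\theta} \geq 1 - \theta^2.$ From (\ref{psitheta}) we conclude that
$$r \frac{d}{dr} \log \Psi(e) = \frac{2 \dot{\theta}}{1 - \theta^2} \geq 2,$$
which is the required monotonicity on $(0, r_1).$

Finally, suppose $r_1 < 1.$ If $e(r_1) < 1,$ then (\ref{ylower}) gives $w(r_1) > 0,$ contrary to the maximality of $r_1.$ Hence $e(r_1) = 1,$ and $\Psi(e) = \infty$ on $[r_1, 1).$
\end{proof}

\section{Sharp estimates on the ball}\label{ball}

\subsection{The Schwarz lemma}

\begin{thm}\label{schwarz}
Let $A$ be a Yang-Mills connection on the open ball $B_R \subset \R^4.$ If $E^+(B_R) < 1,$ then
\begin{equation}\label{schwarzplus}
|F^+(x)| \leq 4 \sqrt{3} \; \Psi \! \left( E^+(B_R) \right) \frac{R^2}{(R^2 - |x|^2)^2}
\end{equation}
for all $x \in B_R.$ If $E(B_R) < 1,$ then likewise
\begin{equation}\label{schwarzfull}
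|F(x)| \leq 4 \sqrt{3} \; \Psi \! \left( E(B_R) \right) \frac{R^2}{(R^2 - |x|^2)^2}.
\end{equation}
For each $x$ and each value of the energy, both bounds are attained.
\end{thm}

\begin{proof}
By exhausting $B_R$ with smaller balls and rescaling, we may assume that $R = 1$ and that $A$ is smooth on $\bar{B}.$ We may also assume $F^+ \not\equiv 0.$ The function $v = u/\sigma$ then vanishes on $\partial B.$ By (\ref{vineq}) and (\ref{isoperimetric}), Lemma \ref{talenti} applies on $\HH^4$ with $\alpha = \beta = 1.$ Proposition \ref{ode} and (\ref{hl}) give
$$v(x)^2 \leq w(0)^2 \leq \lim_{r \to 1} \frac{\Psi(e_w(r))}{r^2} \leq \Psi \! \left( E^+(B) \right).$$
Since $|F^+| = \sqrt{3} \, \sigma^2 v^2,$ this is (\ref{schwarzplus}).

With $\psi = \Psi(t),$ the ratio $\Psi(t)^2 / t = (1 + \psi)^3/(3 + \psi)$ is strictly increasing. Therefore
\begin{equation}\label{superadditive}
\Psi(a)^2 + \Psi(b)^2 \leq \Psi(a + b)^2 \qquad (a, b \geq 0, \; a + b < 1),
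\end{equation}
with equality only if $ab = 0.$ Adding the squares of the estimates for $F^+$ and $F^-$ proves (\ref{schwarzfull}).

The instanton $A_\lambda$ has $\Psi(E(B)) = \lambda^{-2},$ so by (\ref{bpstnorm}) it attains both bounds at $x = 0.$ In the hyperbolic metric, (\ref{schwarzplus}) reads $|F^+|_h \leq \sqrt{3} \, \Psi(E^+(B)),$ and similarly for (\ref{schwarzfull}). Pulling back by an orientation-preserving isometry of $\HH^4$ moves the point of equality to any given $x.$
\end{proof}

\begin{rmk}
By (\ref{asymptotics}), for small energy the bound (\ref{schwarzfull}) at the center is asymptotic to $\frac{\sqrt{2}}{\pi} R^{-2} \|F\|_{L^2}.$ This is the mean-value inequality of the abelian theory. As $E \nearrow 1,$ the bound is asymptotic to $12 \, R^{-2} (1 - E)^{-1/2}.$
\end{rmk}

\subsection{Concentration and monotonicity}

\begin{thm}\label{concentration}
Let $A$ be a Yang-Mills connection on $\HH^4$ with $0 < E^+(B) < 1.$ Define $\lambda$ by $\lambda^{-2} = \Psi(E^+(B)),$ so that $A_\lambda$ has the same self-dual energy on $B.$ If $\Omega$ is a measurable set of hyperbolic volume at most $V(r),$ then
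\begin{equation}\label{faberkrahn}
\int_\Omega |F^+|^2 \, dV \leq \int_{B_r} |F_\lambda|^2 \, dV.
\end{equation}
\end{thm}

\begin{proof}
Apply (\ref{schwarzplus}) at the center of the Euclidean ball of radius $1 - |x|$ about $x.$ The self-dual energy of this ball tends to zero as $|x| \to 1,$ and hence so does $v(x).$ Lemma \ref{talenti} therefore applies to $v.$ By Proposition \ref{ode} and (\ref{hl}),
$$\Psi \! \left( E^+(\Omega) \right) \leq \Psi(e_w(r)) \leq r^2 \, \Psi \! \left( E^+(B) \right) = r^2/\lambda^2.$$
Applying $N$ to both sides gives (\ref{faberkrahn}).
\end{proof}

\begin{cor}\label{lp}
Under the same assumptions, $\|F^+\|_{L^p(\HH^4)} \leq \|F_\lambda\|_{L^p(\HH^4)}$ for $2 \leq p \leq \infty.$
\end{cor}

\begin{proof}
Put $f = |F^+|_h^2$ and $f_\lambda = |F_\lambda|_h^2.$ Given $t > 0,$ let $V(r)$ be the volume of $\{f > t\}.$ By (\ref{faberkrahn}),
$$\int (f - t)_+ \, dV_h \leq \int_{B_r} (f_\lambda - t) \, dV_h \leq \int (f_\lambda - t)_+ \, dV_h.$$
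For $2 < p < \infty,$ multiply by $t^{p/2 - 2}$ and integrate in $t.$ The case $p = 2$ is the definition of $\lambda,$ and $p = \infty$ is Theorem \ref{schwarz}.
\end{proof}

In dimension four, Price's monotonicity formula \cite{price} yields only that $E(B_r)$ is nondecreasing. The next result gives the optimal rate of growth below the threshold. Since $\Psi = \infty$ on $[1, \infty),$ it can be stated without any smallness assumption.

\begin{thm}\label{monotonicity}
For any Yang-Mills connection on $B_R \subset \R^4,$ the functions
$$\frac{\Psi \! \left( E^+(B_r) \right)}{r^2} \qquad \text{and} \qquad \frac{\Psi \! \left( E(B_r) \right)}{r^2}$$
are nondecreasing for $0 < r \leq R.$ Their limits as $r \to 0$ are $|F^+(0)|/(4\sqrt{3})$ and $|F(0)|/(4\sqrt{3}),$ respectively. Both are constant for $A = A_\lambda.$
\end{thm}

\begin{proof}
The limits follow from (\ref{asymptotics}) and $E(B_r) = \frac{1}{16} |F(0)|^2 r^4 + o(r^4),$ together with the same formula for $E^+.$ To compare the first function at two radii, rescale the larger one to $1.$ If $E^+(B) = 0$ or $E^+(B) \geq 1,$ there is nothing to prove. Otherwise, take $\Omega = B_r$ in Theorem \ref{concentration}.

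For $0 \leq t < 1$ and $\psi = \Psi(t),$ let
\begin{equation}\label{hdef}
H(t) = 2 \psi N'(\psi) = \frac{12 \, \psi^2}{(1 + \psi)^4}.
\end{equation}
Regard $E^\pm$ and $E$ as functions of $r.$ The monotonicity just proved is equivalent to $\dot{E}^\pm \geq H(E^\pm)$ wherever $E^\pm < 1.$ The ratio $H(t)/t = 12/((1 + \psi)(3 + \psi))$ is decreasing, so $H$ is subadditive. Hence, wherever $E < 1,$
\begin{equation}\label{edot}
\dot{E} \geq H(E^+) + H(E^-) \geq H(E).
\end{equation}
This is the monotonicity of the second function.
\end{proof}

\subsection{The case of equality}
After a rescaling and an isometry of $\HH^4,$ it suffices to consider the center of the unit ball.

\begin{thm}\label{rigidity}
Let $A$ and $\lambda$ be as in Theorem \ref{concentration}. Equality holds in (\ref{schwarzplus}) at $x = 0$ if and only if $F^+$ takes values in a parallel bundle of subalgebras $\goths \subset \gothg_P$ which is isomorphic, with its bracket, metric, and connection, to the adjoint bundle of $A_\lambda.$

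If $0 < E(B) < 1,$ equality holds in (\ref{schwarzfull}) at $x = 0$ if and only if, for one of the two orientations, this condition holds and $F^- = 0.$
\end{thm}

\begin{proof}
If such a bundle $\goths$ exists, then $F^+$ and $F_\lambda$ act on it in the same way. Since $\su(2)$ has no center, $F^+ = F_\lambda,$ and equality holds.

Conversely, assume equality. By Theorem \ref{monotonicity}, we have $E^+(B_r) = N(r^2/\lambda^2)$ for all $r \leq 1.$ By Theorem \ref{concentration}, each $B_r$ then maximizes $\int_\Omega v^4 \, dV_h$ among sets of the same volume. It follows that $\inf_{B_r} v \geq \sup_{B \setminus B_r} v,$ for otherwise an exchange of two small sets would increase the integral. By continuity, $v$ is constant on $\partial B_r.$ Differentiating $E^+(B_r),$ we conclude that $|F^+| = |F_\lambda|$ on $B.$

Thus $u > 0$ and $-\Delta u = 2u^3,$ so that (a) and (b) of Lemma \ref{subsolution} hold everywhere, in the standard coframe of $\R^4.$ The sections $\xi_a = \phi_a/\ell,$ where $\ell = |F_\lambda|/\sqrt{6},$ form an orthonormal frame of a parallel subbundle $\goths,$ with $[\xi_a, \xi_b] = -\sqrt{2} \, \xi_c$ cyclically. The same reasoning applies to $A_\lambda.$ Matching the two frames identifies $\goths$ with the adjoint bundle of $A_\lambda,$ preserving brackets and metrics, and identifies $F^+$ with $F_\lambda.$

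It remains to compare the two connections. Both preserve the bracket, so their difference has the form $\sum \gamma^a \operatorname{ad} \xi_a$ for real one-forms $\gamma^a.$ By (\ref{closed}), the form $\ell \sum \xi_a \, \omega^a$ is closed for both. Hence $\gamma^a \wedge \omega^b = \gamma^b \wedge \omega^a,$ and taking the Hodge star gives $J_b \gamma^a = J_a \gamma^b.$ Since the $J_a$ anticommute, this is equivalent to
$$J_a \gamma^a = - J_b \gamma^b \qquad (a \neq b; \text{ no summation}).$$
These three equations force $\gamma^1 = \gamma^2 = \gamma^3 = 0.$

The last statement follows from the case of equality in (\ref{superadditive}).
\end{proof}

\section{Consequences}\label{consequences}

We begin with a local form of the gap theorem of \cite{gks}. It says that a Yang-Mills connection has at least as much energy, in every ball about a point, as the standard instanton centered there with the same norm of curvature at the center.

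\begin{cor}\label{localgap}
Let $A$ be Yang-Mills on $B_R,$ with $F^+(0) \neq 0,$ and put $\lambda^2 = 4\sqrt{3}/|F^+(0)|.$ For $0 < r \leq R,$ there holds
$$\int_{B_r} |F^+|^2 \, dV \geq \int_{B_r} |F_\lambda|^2 \, dV \geq 8\pi^2 \left( 1 - \frac{3\lambda^4}{r^4} \right).$$
The same is true with $F$ in place of $F^+$ throughout.
\end{cor}

\begin{proof}
Theorem \ref{monotonicity} gives $E^+(B_r) \geq N(r^2/\lambda^2),$ and similarly for $E.$ By (\ref{ndef}), we have $1 - N(\psi) = N(1/\psi) \leq 3/\psi^2.$
\end{proof}

Letting $r \to \infty$ recovers the gap theorem on $\R^4$ and on the round $S^4.$ Next, we find the best constant in the quartic decay estimate of \cite{uhlenbeck} and \cite{rade}.

\begin{cor}\label{decay}
Let $A$ be a Yang-Mills connection of finite energy on $U = \{ |x| > R \},$ with $E^+(U) < 1.$ Then
$$|F^+(x)| \leq 4\sqrt{3} \; \Psi \! \left( E^+(U) \right) \frac{R^2}{(|x|^2 - R^2)^2}.$$
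The same is true with $F$ and $E$ in place of $F^+$ and $E^+.$ For $A_\lambda,$ the ratio of the two sides tends to $1$ as $|x| \to \infty.$
\end{cor}

\begin{proof}
By Uhlenbeck's theorem \cite{uhlenbeck}, a finite-energy Yang-Mills connection on a punctured four-ball extends smoothly over the puncture, on some extension of the bundle. We may therefore invert in $\partial B_R$ and apply Theorem \ref{schwarz}, with the opposite orientation. The hyperbolic metric of $B_R$ pulls back to $4R^2 (|x|^2 - R^2)^{-2} g_0,$ which gives the estimate. For $A_\lambda,$ (\ref{ndef}) shows that $\Psi(E(U)) = \lambda^2/R^2.$
\end{proof}

There is also a sharp gap between the small and large solutions of the Dirichlet problem.

\begin{cor}\label{dirichlet}
Let $A$ be Yang-Mills on the closed unit ball, and suppose that its restriction $A'$ to the boundary satisfies $\int_{S^3} |F_{A'}|^2 < 3\pi^2.$ Define $\mu \in [0,1)$ by
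$$\int_{S^3} |F_{A'}|^2 = \frac{48 \pi^2 \mu^2}{(1 + \mu)^4}.$$
Then either $E(B) \leq N(\mu)$ or $E(B) \geq 1 - N(\mu).$ For $\mu > 0,$ these two values are attained by $A_\lambda$ with $\lambda^2 = 1/\mu$ and $\lambda^2 = \mu,$ respectively.
\end{cor}

\begin{proof}
The stress-energy tensor $\sum_k \LA F_{ik}, F_{jk} \RA - \frac12 |F|^2 \delta_{ij}$ is trace-free and divergence-free. Contracting it with $x^j$ and applying the divergence theorem gives the Pohozaev identity
$$\int_{S^3} |F|^2 = 2 \int_{S^3} |F_{A'}|^2.$$
Hence $\dot{E} = 12\mu^2/(1 + \mu)^4$ at $r = 1.$ We may assume $E(B) < 1.$ With $\psi = \Psi(E(B)),$ (\ref{hdef}) and (\ref{edot}) give
$$\frac{\psi}{(1 + \psi)^2} \leq \frac{\mu}{(1 + \mu)^2},$$
so that $\psi \leq \mu$ or $\psi \mu \geq 1.$ The alternative now follows from (\ref{ndef}). For $A_\lambda$ we have $\psi = \lambda^{-2},$ and equality holds in (\ref{edot}).
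\end{proof}

Finally, we show that the same function $\Psi$ governs small balls in an arbitrary metric.

\begin{thm}\label{curved}
Let $M$ be a compact oriented Riemannian four-manifold. There exist $R_0 > 0$ and $C_M$ such that every Yang-Mills connection on a geodesic ball $B_R(x_0),$ with $R < R_0,$ satisfies
$$|F^+(x_0)| \leq \frac{4\sqrt{3}}{R^2} \, \Psi \! \left( E^+(B_R(x_0)) + C_M R \right).$$
The same is true with $F$ and $E$ in place of $F^+$ and $E^+.$
\end{thm}

\begin{proof}
As before, we may assume that $A$ is smooth on the closed ball, and that $E^+ = E^+(B_R(x_0))$ lies in $(0,1).$ Rescale the ball to unit radius, and identify it with $B$ by normal coordinates. For $R_0$ small, the resulting metric $g$ satisfies
$$|g - g_0| \leq C_M R^2, \qquad |\nabla r|_g = 1, \qquad \left| \Delta_g r - 3/r \right| \leq C_M R^2 r,$$
and $K \leq C_M R^2$ in (\ref{uineq}). Since $d\sigma/dr = r \sigma^2$ and $\sigma \geq 2,$ it follows that $\Delta_g \sigma \leq (2 + C_M R^2) \sigma^3.$ Let $h = \sigma^2 g$ and $v = u/\sigma.$ By (\ref{uineq}) and (\ref{conformal}),
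$$- \Delta_h v \leq (1 + C_M R^2)(2v + 2v^3) \quad \text{where } v > 0.$$
Hyperbolic areas and volumes agree with those of $h$ up to factors between $\delta$ and $\delta^{-1},$ where $\delta = 1 - C_M R^2.$ By (\ref{isoperimetric}) and the concavity of $I,$
$$|\partial \Omega|_h \geq \delta \, I(\delta |\Omega|_h) \geq \delta^2 I(|\Omega|_h).$$
Lemma \ref{talenti} therefore applies with $\alpha \beta = 1 + \kappa,$ where $0 \leq \kappa \leq C_M R^2.$ Let $w$ be the resulting function.

We remove the factor $1 + \kappa$ by modifying $w.$ Put $w_1 = \sqrt{1 + \kappa} \, w$ and $\tilde{w} = w_1 + \kappa.$ Since $w_1 \leq 1 + 3w_1^2,$ we have
$$(1 + \kappa)^{3/2} (w + w^3) = w_1 + w_1^3 + \kappa w_1 \leq \tilde{w} + \tilde{w}^3.$$
Multiplying (\ref{radialab}) by $\sqrt{1 + \kappa},$ we see that $\tilde{w}$ satisfies (\ref{radial}).

Now take $r = 1 - R,$ so that $V(r)$ is at most a universal multiple of $R^{-3}.$ Minkowski's inequality and (\ref{hl}) give
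$$e_{\tilde{w}}(r)^{1/4} \leq \sqrt{1 + \kappa} \, (E^+)^{1/4} + C_M R^{5/4},$$
and hence $e_{\tilde{w}}(r) \leq E^+ + C_M R.$ By Proposition \ref{ode},
$$\frac{R^2 |F^+(x_0)|}{4\sqrt{3}} = v(0)^2 \leq \tilde{w}(0)^2 \leq (1 - R)^{-2} \, \Psi \! \left( E^+ + C_M R \right).$$
By (\ref{ndef}), we have $(\log \Psi)' = (1 + \Psi)^4/(6\Psi^2) \geq 8/3.$ The factor $(1 - R)^{-2}$ can therefore be absorbed by increasing $C_M.$ The estimate for the full curvature follows from (\ref{superadditive}).
\end{proof}

\end{document}
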